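\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\usepackage[a4paper,top=3.3cm,bottom=3cm,left=3cm,right=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{col}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dis}{d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}

\title[Good locally testable codes with the multiplication property]{Good locally testable codes with the multiplication property from Cartesian codes over group algebras}
\author{Claude}
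\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct locally testable codes with constant rate, relative distance and query complexity that have the multiplication property. For every $t$ we obtain, over a fixed finite field of any prescribed characteristic, explicit and arbitrarily long codes $C_1\subseteq\dots\subseteq C_t$, all of them good and locally testable, such that the componentwise product of $C_i$ and $C_j$ lies in $C_{i+j}$ whenever $i+j\leq t$. The codewords are evaluations on a Cartesian grid of polynomials with coefficients in a group algebra. We also obtain good Tanner codes, on graphs of constant degree, whose local codes are generalized Reed-Solomon codes of arbitrarily small rate.
\end{abstract}

\maketitle

\section*{Introduction}

A locally testable code (LTC) is a code for which one can detect that a word is far from every codeword by reading a few of its symbols \cite{GS}. These codes arose in the study of probabilistically checkable proofs (PCPs), where the first examples were codes of polynomials. Such codes have a second feature that proof systems use: the componentwise product of two codewords lies in another code of the same kind, which still has large distance. This is the \textit{multiplication property}, and it is what makes nonlinear constraints on encoded data checkable \cite{Meir}.

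Each of the two features is known to be compatible with constant rate and constant relative distance. Algebraic geometry codes have the multiplication property, which underlies their use in secure computation \cite{CC} and in transversal quantum gates (see \cite{SJ} for a recent instance). Their tensor powers can be tested with $n^{\epsilon}$ queries, $n$ being the length \cite{BKKMS}. Good LTCs with a constant number of queries were found by Dinur, Evra, Livne, Lubotzky and Mozes \cite{DELLM} and by Panteleev and Kalachev \cite{PK}; see \cite{CHLT} for recent work on the quantum version.

Whether a good LTC with a constant number of queries can have the multiplication property has remained open. The obstacle is the rate. The codes in \cite{DELLM,PK}, like the expander codes in \cite{Tan,SS}, are defined by local constraints, and their dimension is bounded by subtracting the number of constraints from the length. This count requires local codes of rate above $1/2$, whereas the square of a Reed-Solomon code of rate above $1/2$ is the whole space.

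Two earlier works come closest. Dinur, Liu and Zhang \cite{DLZ} attacked the problem by placing Reed-Solomon constraints on a high-dimensional expander. For small local rate their codes are locally testable and have the multiplication property, but they are not known to have constant rate. Kopparty and Tamo \cite{KT} obtained Tanner codes of constant rate with Reed-Solomon constraints of any fixed rate, on graphs whose degree grows with the length.

In this paper we solve the problem. Our construction has features in common with the work of Galindo, Hernando and Mart\'in-Cruz \cite{GHM} on locally recoverable codes. They evaluate monomials on a Cartesian grid, so that the axis-parallel lines are MDS recovery sets. They also group the exponents into Frobenius-conjugate pairs, so that a code built from points of a quadratic extension descends to the smaller field. The lines then become longer than that field would suggest.

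We too use a grid and its lines, and we pair conjugate matrices. A suitable product of two matrices over $\F_{q^2}[T]$ with conjugate determinants is fixed by Frobenius. This produces $q^2-q$ generators, indexed by the points of $\F_{q^2}\setminus\F_q$, of an arbitrarily large finite group $G$ of matrices defined over $\F_q$. Because $G$ is defined over the smaller field, every function on $G$ has an extension whose degree along the lines is $O(q)$, uniformly in $\#G$ (Propositions \ref{interp} and \ref{restr}). The lines have about $q^2$ points. Hence the local rate is $O(1/q)$ while the dimension is at least $\#G$, and no constraints are counted. The same extension also proves that the underlying graphs expand (Proposition \ref{expand}).

Our main results are Theorems \ref{thmuni} and \ref{thmbiv}. The first gives good Tanner codes of constant degree with the multiplication property. The second gives good LTCs with that property. For every prime power $q\geq 2^{20}$, these LTCs are defined over $\F_{q^2}$ and allow $\lfloor (q-1)/120\rfloor$ factors. They have rate at least $q^{-4}$, relative distance at least $1/(111q)$, and a test with at most $q^4$ queries. Apart from basic algebra and algebraic geometry, the proofs rely on two cited results: Lang's theorem \cite{Lang} and the bivariate testing theorem of Polishchuk and Spielman \cite{PS}.

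Section \ref{defs} contains the definitions, and Section \ref{local} describes the local codes. Section \ref{group} is the core of the paper: it constructs the groups and proves the extension result. The codes are given in Section \ref{codes}, where Subsection \ref{uni} treats the univariate case and Subsection \ref{biv} the bivariate one.

\section{Locally testable codes and the multiplication property}\label{defs}

All our codes are linear. We write $\dis(\mathbf{z},C)$ for the Hamming distance from a word $\mathbf{z}$ to a code $C$, and $C*C'$ for the span of the componentwise products of a word of $C$ and a word of $C'$.

\begin{mydef}\label{ltc}
A code $C$ of length $n$ is \textit{$(w,\kappa)$-locally testable} if there is a nonempty list of sets of coordinates, each of size at most $w$, with the following property. For every word $\mathbf{z}$, the fraction of sets $I$ in the list such that $\mathbf{z}|_I$ is not the restriction of a codeword is at least $\kappa\dis(\mathbf{z},C)/n$.
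\end{mydef}

\begin{mydef}\label{chain}
A \textit{multiplicative chain} is a sequence of codes $C_1\subseteq\dots\subseteq C_t$ containing the all-one word and such that $C_i*C_j\subseteq C_{i+j}$ whenever $i+j\leq t$.
\end{mydef}

Consider a family of multiplicative chains with fixed $t$, over a fixed field, whose lengths tend to infinity. It is \textit{good} if the rate of $C_1$ and the relative distance of $C_t$ are bounded away from zero. It is \textit{locally testable} if all its codes are $(w,\kappa)$-locally testable for some fixed $w$ and $\kappa>0$. The problem is to find a good locally testable family with $t\geq 2$.

\section{The local Cartesian codes}\label{local}

Throughout the paper, $q\geq 121$ is a power of a prime $p$, $\F:=\F_{q^2}$, and $K$ is an algebraic closure of $\F$. Set
$$P:=\F\setminus\F_q,\qquad \ell:=\#P=q^2-q.$$
Fix $\theta\in P$, and put $\bar\theta:=\theta^q$ and $\varepsilon:=\theta-\bar\theta$. For $x\in P$ define
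$$x^*:=\frac{\varepsilon}{x^q-x}-x.$$

\begin{lemma}\label{star}
For $x\in P$, the sum $x+x^*$ is a nonzero element of $\F_q$, and $(x^*)^q-x^*=-(x^q-x)$. The map $x\mapsto x^*$ is a permutation of $P$.
\end{lemma}

\begin{proof}
Raising to the $q$th power changes the sign of both $\varepsilon$ and $x^q-x$, so it fixes their quotient $x+x^*$. This gives the first two claims and shows that $x^*\in P$. The map is injective because $x=-x^*-\varepsilon/((x^*)^q-x^*)$.
\end{proof}

For an integer $k\geq 0$, consider the $K$-vector space
$$L_k:=\left\{\frac{h(X)}{(X^q-X)^k}\ \middle|\ h\in K[X],\ \deg h\leq 2kq\right\}.$$
It consists of the rational functions with poles of order at most $k$ at the points of $\F_q$, a pole of order at most $kq$ at infinity, and no other poles. Its dimension is $2kq+1$. A nonzero element of $L_k$ has at most $2kq$ zeros in $P$, counted with multiplicity.

\begin{mydef}
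The \textit{line codes} $A_k^0,A_k^1\subseteq\F^P$ are
$$A_k^0:=\left\{(\varphi(x))_{x\in P}\right\},\qquad A_k^1:=\left\{(\varphi(x^*))_{x\in P}\right\},$$
where $\varphi$ runs over $L_k\cap\F(X)$. For $i,j\in\{0,1\}$, the \textit{grid code} $A_k^i\otimes A_k^j$ consists of the arrays $M\colon P\times P\to\F$ such that $M(\cdot,y)\in A_k^i$ for all $y$ and $M(x,\cdot)\in A_k^j$ for all $x$.
\end{mydef}

The line codes are generalized Reed-Solomon codes. After permuting and rescaling rows and columns, each grid code is the monomial-Cartesian code \cite{LMS,GHM} on $P\times P$ with exponent set $\{0,\dots,2kq\}^2$. The next statement follows at once from the description of $L_k$.

\begin{prop}\label{linecodes}
The code $A_k^i$ contains the all-one word, $A_k^i\subseteq A_{k+1}^i$, and $A_k^i*A_{k'}^i\subseteq A_{k+k'}^i$. The grid codes have the same three properties. If $k\leq (q-1)/8$, then $2kq\leq\ell/4$ and $A_k^i$ has minimum distance at least $3\ell/4$.
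\end{prop}

We will use the bivariate testing theorem of Polishchuk and Spielman. See also \cite{BCIKS}, where the proof of the divisibility lemma behind it is amended.

\begin{prop}\label{PSthm}\cite{PS}
Let $P$ be a set of $\ell$ elements of a field, and let $M$ and $M'$ be functions on $P\times P$. Assume that all the functions $M(\cdot,y)$ and $M'(x,\cdot)$ are polynomials of degree at most $d$. Let $\delta>0$ satisfy $\ell>2\delta\ell+2d$, and suppose that $M$ and $M'$ differ at fewer than $\delta^2\ell^2$ points. Then there is a polynomial $M''$, of degree at most $d$ in each variable, such that $M''\neq M$ or $M''\neq M'$ at fewer than $2\delta^2\ell^2$ points.
\end{prop}

\begin{col}\label{agree}
Let $k\leq(q-1)/8$. Let $M$ and $M'$ be arrays that differ at $m$ points, with $M(\cdot,y)\in A_k^i$ for all $y$ and $M'(x,\cdot)\in A_k^j$ for all $x$. Then some $M''\in A_k^i\otimes A_k^j$ satisfies
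$$\#\{y\mid M''(\cdot,y)\neq M(\cdot,y)\}+\#\{x\mid M''(x,\cdot)\neq M'(x,\cdot)\}\leq\frac{32m}{\ell}.$$
\end{col}

\begin{proof}
The left-hand side never exceeds $2\ell$, so we may assume $m<\ell^2/16$. Choose $\delta$ with $m<\delta^2\ell^2<\min\{m+\frac12,\ell^2/16\}$. After permuting and rescaling rows and columns, Proposition \ref{PSthm} applies with $d=2kq\leq\ell/4$. It gives an array $M''$ that differs from each of $M$ and $M'$ at no more than $2m$ points. Every line counted in the statement contains at least $3\ell/4$ of these points. Hence the left-hand side is at most $16m/(3\ell)$.
\end{proof}

\section{Low-degree extension of functions on a group}\label{group}

\subsection{Conjugate pairs of matrices}\label{matrices}

For a commutative $\F_q$-algebra $S$, let $\sigma$ be the ring endomorphism of $S[T]$ that fixes $T$ and raises the coefficients to the $q$th power. It also acts on $S[T]/(T^s)$, and it acts on matrices entry by entry. Define
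$$B_\eta(x):=\begin{pmatrix}x&x^2+\eta-T\\1&x\end{pmatrix},\qquad \det B_\eta(x)=T-\eta.$$
The second identity below is the matrix form of Adler's map, which comes from the theory of integrable systems \cite{Adl,SV}.

\begin{lemma}\label{adler}
We have $B_\eta(x)B_\eta(-x)=(\eta-T)I$. If $x+y$ is invertible, then
\begin{equation}\label{swap}
B_\eta(x)B_{\eta'}(y)=B_{\eta'}(x+d)\,B_\eta(y-d),\qquad\text{where } d=\frac{\eta-\eta'}{x+y}.
\end{equation}
\end{lemma}

\begin{proof}
Put $a=\eta-T$, $a'=\eta'-T$ and $c=x+y$. Then
\begin{equation}\label{product}
B_\eta(x)B_{\eta'}(y)=\begin{pmatrix}xc+a&xyc+xa'+ya\\c&yc+a'\end{pmatrix}.
\end{equation}
The first claim is the case $a=a'$, $c=0$. For the second, replace $(x,y,a,a')$ by $(x+d,y-d,a',a)$. Since $dc=a-a'$, none of the four entries changes.
\end{proof}

Write $B:=B_\theta$ and $\bar B:=B_{\bar\theta}$. As $\theta$ and $\bar\theta$ are conjugate,
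\begin{equation}\label{conj}
\sigma(B(x))=\bar B(x^q)\quad\text{and}\quad\sigma(\bar B(x))=B(x^q)
\end{equation}
for $x$ in any commutative $K$-algebra. The next result is our counterpart of the closed pairs of exponents in \cite{GHM}.

\begin{prop}\label{descent}
For every $x\in P$, the entries of $\gamma_x:=B(x)\bar B(x^*)$ belong to $\F_q[T]$ and have degree at most one. Its determinant is $\pi(T):=(T-\theta)(T-\bar\theta)$.
\end{prop}

\begin{proof}
Apply (\ref{swap}) with $d=\varepsilon/(x+x^*)=x^q-x$. By Lemma \ref{star} and (\ref{conj}),
$$\gamma_x=\bar B(x^q)B((x^*)^q)=\sigma(\gamma_x).$$
The degree is read from (\ref{product}), and the determinant is clear.
\end{proof}

Fix $x_0\in P$ and an integer $s\geq1$. Since $\pi(0)\neq 0$, the matrices $\gamma_x$ define elements of $H:=\GL_2(\F_q[T]/(T^s))$. Set
$$a_x:=\gamma_x\gamma_{x_0}^{-1}\in H,\qquad G=G_s:=\langle a_x\mid x\in P\rangle.$$
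Notice that $a_{x_0}=1$. We keep $q$ fixed and let $s$ grow.

\begin{lemma}\label{size}
We have $s/2\leq\#G_s\leq\#G_{s+1}\leq q^4\,\#G_s$.
\end{lemma}

\begin{proof}
Reduction modulo $T^s$ maps $G_{s+1}$ onto $G_s$, with kernel of order at most $q^4$. It remains to prove the first inequality.

Let $J=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $\gamma=\gamma_{x_0}$. We have $B_\eta(x\pm1)=(I\pm J)B_\eta(x)(I\pm J)$ and $(x_0+1)^*=x_0^*-1$. Hence $\gamma_{x_0+1}=(I+J)\gamma(I-J)$. Over the field $\F_q(T)$, the matrix $a=\gamma_{x_0+1}\gamma^{-1}$ has trace
$$2-\tr(J\gamma J\gamma^{-1})=2+\frac{(x_0+x_0^*)^2}{\pi(T)}.$$
This is not constant, so $a$ has infinite order. Take $m=\#G_s$. Then $\pi^m(a^m-I)$ is a nonzero polynomial matrix of degree at most $2m$, and it is divisible by $T^s$. Therefore $s\leq 2m$.
\end{proof}

\subsection{A surface with two families of curves}\label{surface}

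Regard $\mathbf{H}:=\GL_2(K[T]/(T^s))$ as an algebraic group over $K$. It is open in an affine space, hence connected. By Lang's theorem \cite{Lang}, the map $g\mapsto\sigma(g)^{-1}g$ is a finite \'etale covering $\mathbf{H}\to\mathbf{H}$ whose fibres are the cosets $Hg$. Define
$$\Phi(u,v):=\bar B(v)^{-1}B(u),\qquad Y:=\left\{(u,v,g)\in\mathbb{A}^2\times\mathbf{H}\ \middle|\ g=\sigma(g)\,\Phi(u,v)\right\}.$$
The projection $Y\to\mathbb{A}^2$ is the pullback of that covering under $\Phi$, so it is finite and \'etale. In particular $Y$ is a smooth affine surface, and its irreducible components are disjoint. The group $H$ acts on $Y$ by $h\cdot(u,v,g)=(u,v,hg)$.

By Lemma \ref{adler},
$$\Phi=(\bar\theta-T)^{-1}\bar B(-v)B(u)\quad\text{and}\quad\Phi^{-1}=(\theta-T)^{-1}B(-u)\bar B(v).$$
Formula (\ref{product}) then shows that \textit{the entries of $\Phi$ and $\Phi^{-1}$ are polynomials of total degree at most $3$ in $u$ and $v$}, with coefficients in $K[T]/(T^s)$. This bound does not depend on $s$, and it is the source of the uniformity in what follows.

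\begin{prop}\label{curves}
The formulas
\begin{align*}
\alpha(x)&:=\left(x,\ x^q,\ B(x)\right),\\
\beta(y)&:=\left(-y-\frac{\varepsilon}{y^q-y},\ -y^q-\frac{\varepsilon}{y^q-y},\ \gamma_{x_0}\bar B(y)^{-1}\right)
\end{align*}
define nonconstant morphisms $\alpha\colon\mathbb{A}^1\to Y$ and $\beta\colon\mathbb{A}^1\setminus\F_q\to Y$. They satisfy
\begin{equation}\label{meet}
\alpha(x)=a_x\cdot\beta(x^*)\quad\text{for all } x\in P.
\end{equation}
For any $g,h\in G$, the images of $g\alpha$ and $h\beta$ have different closures.
\end{prop}

\begin{proof}
That $\alpha$ maps to $Y$ is immediate from (\ref{conj}). For $\beta$, put $d=\varepsilon/(y^q-y)$ and $g=\gamma_{x_0}\bar B(y)^{-1}$. By Lemma \ref{adler},
\begin{align*}
\sigma(g)^{-1}g&=B(y^q)\bar B(y)^{-1}=(\bar\theta-T)^{-1}B(y^q)\bar B(-y)\\
&=(\bar\theta-T)^{-1}\bar B(y^q+d)B(-y-d)=\Phi(-y-d,-y^q-d).
\end{align*}

Now let $y=x^*$. Lemma \ref{star} gives $-d=x+y=x^q+y^q$, so the first two coordinates of $\beta(y)$ are $x$ and $x^q$. Moreover $a_x\gamma_{x_0}\bar B(x^*)^{-1}=B(x)$, which proves (\ref{meet}).

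Finally, the function $v-u^q$ vanishes on $g\alpha$, while on $h\beta$ it is the nonzero rational function $d^q-d$.
\end{proof}

\begin{remark}
The two families of curves imitate the supersingular locus of a Hilbert modular surface at an inert prime \cite{BG}, with Drinfeld's shtukas \cite{Dri} in place of abelian surfaces. This analogy suggested the construction, but none of that theory is used.
\end{remark}

\subsection{Functions of bounded degree}\label{degree}

Let $\R$ be the coordinate ring of $Y$. Let $\Omega$ be the completion of an algebraic closure of $K((\tau))$, with its non-archimedean absolute value. It is algebraically closed, and the nonzero elements of $K$ have absolute value one. For $z=(u,v,g)\in Y(\Omega)$, set $\|z\|:=\max\{1,|u|,|v|\}$.

\begin{mydef}
For a real number $k\geq0$, the \textit{functions of degree at most $k$} are the elements of
$$\R_k:=\left\{f\in\R\ \middle|\ |f(z)|\leq\|z\|^k\text{ for all } z\in Y(\Omega)\right\}.$$
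\end{mydef}

The sets $\R_k$ are increasing $K$-subspaces, and $\R_k\R_{k'}\subseteq\R_{k+k'}$. A polynomial in $u$ and $v$ of total degree at most $k$ lies in $\R_k$. Every $f\in\R$ satisfies a monic equation over $K[u,v]$, so it lies in $\R_k$ for some $k$.

\begin{prop}\label{restr}
Let $k\geq 0$ be an integer, $f\in\R_k$ and $g\in G$. Then the rational functions $f(g\alpha(X))$ and $f(g\beta(X))$ belong to $L_k$.
\end{prop}

\begin{proof}
Both functions are regular outside $\F_q\cup\{\infty\}$, and the first is also regular on $\F_q$. At $X=1/\tau$ we have $\|g\alpha(X)\|=\|g\beta(X)\|=|\tau|^{-q}$, so the poles at infinity have order at most $kq$. At $X=c+\tau$ with $c\in\F_q$ we have $\|g\beta(X)\|=|\tau|^{-1}$, so the pole at $c$ has order at most $k$.
\end{proof}

Since $\R$ is \'etale over $K[u,v]$, there is a unique $K$-algebra homomorphism
\begin{equation}\label{taylor}
\R\to\R[[U,V]],\qquad f\mapsto\sum_{i,j\geq0}(D_{ij}f)\,U^iV^j,
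\end{equation}
with $u\mapsto u+U$, $v\mapsto v+V$ and $D_{00}f=f$. The operators $D_{ij}$ are the Hasse derivatives. At a point $z\in Y(K)$, the functions $u-u(z)$ and $v-v(z)$ are local parameters, and the values $(D_{ij}f)(z)$ are the Taylor coefficients of $f$ in these parameters.

\begin{lemma}\label{cauchy}
For all $k$, $i$ and $j$, we have $D_{ij}\R_k\subseteq\R_{k+6(i+j)}$.
\end{lemma}

\begin{proof}
Fix $z=(u,v,g)\in Y(\Omega)$ and put $\rho=\|z\|$. Choose $r\in|\Omega^\times|$ with $\lambda:=\rho^6r<1$; in particular $r<1$. Let $S\subseteq\Omega[[U,V]]$ be the algebra of series that converge on the polydisc $|U|,|V|\leq r$. It is complete for the multiplicative norm
$$\Big|\sum c_{ij}U^iV^j\Big|_r:=\max_{i,j}|c_{ij}|\,r^{i+j},$$
which is also the supremum norm on the $\Omega$-points of the polydisc. For a matrix $N$ over $S[T]/(T^s)$, let $|N|_r$ be the largest norm of a $T$-coefficient of an entry. This norm is ultrametric and submultiplicative, and $|\sigma(N)|_r=|N|_r^q$.

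We first extend $z$ to a section of $Y$ over the polydisc. Write $\Phi=\Phi(u,v)$ and $\Phi'=\Phi(u+U,v+V)$. The degree bound in Subsection \ref{surface} gives
$$|\Phi^{-1}|_r\leq\rho^3,\qquad|\Phi'|_r\leq\rho^3,\qquad|\Phi'-\Phi|_r\leq\rho^2r.$$
Define
$$N_0:=\Phi^{-1}(\Phi'-\Phi),\qquad N_{m+1}:=\Phi^{-1}\sigma(N_m)\Phi'.$$
Then $|N_0|_r\leq\lambda/\rho$ and $|N_{m+1}|_r\leq\rho^6|N_m|_r^q$. As $q\geq7$, induction gives $|N_m|_r\leq\lambda^{q^m}/\rho$.

Hence $N:=I+\sum_{m\geq0}N_m$ converges. It is invertible because $|N-I|_r<1$, it equals $I$ at $U=V=0$, and it satisfies $N=\Phi^{-1}\sigma(N)\Phi'$. Using $\sigma(g)=g\Phi^{-1}$, we obtain
$$\sigma(gN)\Phi'=g\Phi^{-1}\sigma(N)\Phi'=gN.$$
So $(u+U,v+V,gN)$ is a point of $Y$ with values in $S$, and it specializes to $z$ at the origin.

Lifts along an \'etale morphism are unique. Therefore the homomorphism $\R\to S$ given by this point is (\ref{taylor}) followed by evaluation at $z$. Every point $z'\in Y(\Omega)$ obtained by specializing $(U,V)$ in the polydisc has $\|z'\|=\rho$, because $r<1$. Thus the image of any $f\in\R_k$ has norm at most $\rho^k$, that is,
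$$|(D_{ij}f)(z)|\,r^{i+j}\leq\rho^k.$$
Letting $r$ tend to $\rho^{-6}$ finishes the proof.
\end{proof}

We can now prove the main result of this section. The proof lowers the degree of a function by means of the Cartier operator. This use of Frobenius is borrowed from the work on Fujita's freeness conjecture in positive characteristic \cite{Smi,Kee}.

\begin{prop}\label{interp}
Every $K$-valued function on a fibre of $Y\to\mathbb{A}^2$ is the restriction of an element of $\R_{15}$.
\end{prop}

\begin{proof}
Consider the fibre over $(u_0,v_0)\in K^2$, and put $\tilde u=u-u_0$ and $\tilde v=v-v_0$. It suffices to treat the indicator function of one point. Choose any $f\in\R$ that restricts to this indicator, and let $k$ be such that $f\in\R_k$.

Let $Q\geq k$ be a power of $p$. The monomials $\tilde u^i\tilde v^j$ with $0\leq i,j<Q$ form a basis of $K[u,v]$ over its subring of $Q$th powers. The same holds for $\R$, since the relative Frobenius of an \'etale morphism is an isomorphism. Thus
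$$f=\sum_{0\leq i,j<Q}f_{ij}^Q\,\tilde u^i\tilde v^j,\qquad f_{ij}\in\R.$$
On the fibre we have $f_{00}^Q=f$, so $f_{00}$ restricts to the same indicator.

The image of a $Q$th power under (\ref{taylor}) is a series in $U^Q$ and $V^Q$. Hence $D:=D_{Q-1,Q-1}$ commutes with multiplication by $Q$th powers. Apply $D$ to the monomial $\tilde u^{Q-1+i}\tilde v^{Q-1+j}$, where $0\leq i,j<Q$. The result is $1$ if $i=j=0$. If $i\geq1$ it is $0$, because $\tilde u^{Q-1+i}=\tilde u^Q\tilde u^{i-1}$ and $i-1<Q-1$. The case $j\geq1$ is symmetric. Therefore
$$f_{00}^Q=D\left(\tilde u^{Q-1}\tilde v^{Q-1}f\right).$$
By Lemma \ref{cauchy}, this function has degree at most $k+2(Q-1)+12(Q-1)\leq 15Q$. It follows that $f_{00}\in\R_{15}$.
\end{proof}

Next we translate this result to the group algebra $\F[G]$. Given a code $A\subseteq\F^P$, we say that a family $(c_x)_{x\in P}$ of elements of $\F[G]$ \textit{has coefficients in $A$} if, for each $g\in G$, the coefficients of $g$ in the elements $c_x$ form a word of $A$. This property is preserved when one $\F$-linear map $\F[G]\to\F[G]$ is applied to all the $c_x$. We use the same terminology for families indexed by $P\times P$.

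\begin{col}\label{factor}
There are elements $e_x\in\F[G]$, $x\in P$, such that $e_{x_0}=1$, the family $(e_x)_x$ has coefficients in $A_{15}^0$, and the family $(e_xa_x)_x$ has coefficients in $A_{15}^1$.
\end{col}

\begin{proof}
The points $g\alpha(x_0)$, $g\in G$, are distinct and lie in one fibre. By Proposition \ref{interp}, some $f\in\R_{15}$ takes the value $1$ at $\alpha(x_0)$ and $0$ at the others. Put
$$e_x=\sum_{g\in G}f(g\alpha(x))\,g\in K[G].$$
Then $e_{x_0}=1$ and, by (\ref{meet}),
$$e_xa_x=\sum_{g\in G}f(ga_x\beta(x^*))\,ga_x=\sum_{h\in G}f(h\beta(x^*))\,h.$$
By Proposition \ref{restr}, the two families have coefficients in the $K$-spans of $A_{15}^0$ and $A_{15}^1$.

Finally, apply to every coefficient a fixed $\F$-linear map $K\to\F$ that sends $1$ to $1$. This takes the $K$-span of a code over $\F$ to that code. It also commutes with multiplication by elements of $G$ and keeps $e_{x_0}=1$.
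\end{proof}

\section{Good codes with the multiplication property}\label{codes}

\subsection{The univariate case}\label{uni}

Let $\Gamma$ be the bipartite multigraph with vertex set $G\times\{0,1\}$ and edge set $G\times P$, where the edge $(g,x)$ joins $(g,0)$ and $(ga_x,1)$. We call $x$ the \textit{label} of this edge. Every vertex meets exactly one edge with each label. The graph is connected, because $a_{x_0}=1$ and the elements $a_x$ generate $G$.

Our first result says that the dense subgraphs of $\Gamma$ are large. The proof is a multiplicity argument in the style of Stepanov \cite{Ste}.

\begin{prop}\label{expand}
Let $W$ be a set of vertices of $\Gamma$ with $0<\#W<\#G/(31q)$. Then some vertex of $W$ meets at most $42q$ edges having both ends in $W$.
\end{prop}

\begin{proof}
Attach to the vertex $w=(g,0)$ the map $\psi_w=g\alpha$, and to the vertex $w=(g,1)$ the map $\psi_w=g\beta$. Let $E_w\subseteq Y$ be the closure of the image of $\psi_w$, which is an irreducible curve. By Proposition \ref{curves}, the two ends of an edge $(g,x)$ give two different curves through the point
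$$g\alpha(x)=ga_x\beta(x^*).$$
The edges at a fixed vertex $w$ correspond in this way to different values in $P$ of the parameter of $\psi_w$. As $\Gamma$ is connected, all the curves lie in a single irreducible component $Y_0$ of $Y$.

By Proposition \ref{interp}, there is a subspace of $\R_{15}$ of dimension $\#G$ that restricts injectively to the points $g\alpha(x_0)$, $g\in G$, and hence to $Y_0$. By Proposition \ref{restr}, vanishing on one curve $E_w$ imposes at most $30q+1$ linear conditions on this subspace. Since $(30q+1)\#W<\#G$, there is a function $f\in\R_{15}$ that vanishes on $E_w$ for all $w\in W$ but is not identically zero on $Y_0$.

Let $\mu\geq1$ be the least order of vanishing of $f$ along these curves, and suppose that it is attained at $w\in W$. At a general point of $E_w$ the multiplicity of $f$ is exactly $\mu$. Thus some derivative $f'=D_{ij}f$ with $i+j=\mu$ is not identically zero on $E_w$. By Lemma \ref{cauchy} and Proposition \ref{restr}, $f'\circ\psi_w$ is a nonzero element of $L_{15+6\mu}$. The number of its zeros in $P$, counted with multiplicity, is at most
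$$2q(15+6\mu)\leq42q\mu.$$

Now take an edge that joins $w$ to a vertex $w'\in W$. The corresponding point of $Y$ lies on the two different curves $E_w$ and $E_{w'}$, and $f$ vanishes to order at least $\mu$ along each of them. Since $Y$ is smooth, $f$ has multiplicity at least $2\mu$ at that point, and so $f'$ has multiplicity at least $\mu$ there. Each such edge therefore gives its own zero of $f'\circ\psi_w$ of order at least $\mu$. There are at most $42q$ of them.
\end{proof}

\begin{mydef}
The code $\E_k\subseteq\F^{G\times P}$ consists of the words $c$ such that
$$\left(c(ha_x^{-i},x)\right)_{x\in P}\in A_k^i\quad\text{for all } h\in G \text{ and } i\in\{0,1\}.$$
That is, $\E_k$ is the Tanner code on $\Gamma$ with local code $A_k^i$ at the vertex $(h,i)$.
\end{mydef}

\begin{prop}\label{unipar}
Let $15\leq k\leq(q-1)/8$. Then $\E_k$ has dimension at least $\#G$ and relative distance at least $3/(248q)$.
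\end{prop}

\begin{proof}
Identify a word $c$ with the family of elements $c_x=\sum_gc(g,x)g$ of $\F[G]$. Then $c\in\E_k$ if and only if $(c_xa_x^i)_x$ has coefficients in $A_k^i$ for $i=0,1$. By Corollary \ref{factor}, every $m\in\F[G]$ gives a codeword $c_x=me_x$, and $c_{x_0}=m$. This proves the bound on the dimension.

Let $c$ be a nonzero codeword, and let $W$ be the set of ends of the edges in its support. Each vertex of $W$ meets at least $3\ell/4>42q$ of these edges. Proposition \ref{expand} gives $\#W\geq\#G/(31q)$. Hence the weight of $c$ is at least $\frac38\ell\,\#W\geq3\ell\,\#G/(248q)$.
\end{proof}

Combining Propositions \ref{linecodes} and \ref{unipar} with Lemma \ref{size}, we obtain our first main result.

\begin{thm}\label{thmuni}
Let $t\geq1$ and let $q>120t$ be a prime power. As $s$ tends to infinity, the codes $\E_{15}\subseteq\E_{30}\subseteq\dots\subseteq\E_{15t}$ form a good family of multiplicative chains over $\F_{q^2}$. They are Tanner codes on a $(q^2-q)$-regular bipartite multigraph, and the local codes of $\E_{15j}$ are generalized Reed-Solomon codes of dimension $30jq+1$. All of them have rate at least $q^{-2}$ and relative distance at least $1/(83q)$.
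\end{thm}

\subsection{The bivariate case}\label{biv}

We now let the generators act on both sides of $G$. This gives the left-right Cayley complex of \cite{DELLM}, in the four-partite form used in \cite{PK,LZ}.

Its \textit{squares} are the elements of $G\times P\times P$, and its \textit{vertices} are the elements of $G\times\{0,1\}^2$. The square $(g,x,y)$ has the four vertices
$$(a_y^{-j}ga_x^i,\ i,\ j),\qquad i,j\in\{0,1\}.$$
A \textit{horizontal edge} with label $x$ joins $(h,0,j)$ and $(ha_x,1,j)$. A \textit{vertical edge} with label $y$ joins $(h,i,0)$ and $(a_y^{-1}h,i,1)$. The sides of the square $(g,x,y)$ are two horizontal edges with label $x$ and two vertical edges with label $y$.

The horizontal edges form two copies of $\Gamma$. So do the vertical edges, by means of the map $h\mapsto h^{-1}$. Each vertex belongs to two of these four copies and meets $2\ell$ edges.

The squares at a vertex $w=(h,i,j)$ are indexed by $P\times P$. For a function $c$ on the squares, its \textit{view} at $w$ is the array
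$$c|_w(x,y):=c(a_y^jha_x^{-i},x,y).$$
The squares along a horizontal edge with label $x$ form the line $\{x\}\times P$ in the views at both of its ends, with the same indexing. The same holds for a vertical edge with label $y$ and the line $P\times\{y\}$.

\begin{mydef}
Attach to the vertex $w=(h,i,j)$ the grid code $A_k(w):=A_k^i\otimes A_k^j$. The code $\C_k$, of length $n=\ell^2\,\#G$, is
$$\C_k:=\left\{c\in\F^{G\times P\times P}\ \middle|\ c|_w\in A_k(w)\text{ for every vertex } w\right\}.$$
\end{mydef}

By Proposition \ref{linecodes}, these codes contain the all-one word, $\C_k\subseteq\C_{k+1}$, and $\C_k*\C_{k'}\subseteq\C_{k+k'}$. Their distance is bounded one coordinate at a time, as is done for Cartesian codes in \cite{GHM}.

\begin{prop}\label{bivpar}
Let $15\leq k\leq(q-1)/8$. The projection of $\C_k$ to the coordinates $G\times\{(x_0,x_0)\}$ is surjective, and $\C_k$ has relative distance at least $1/(111q)$.
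\end{prop}

\begin{proof}
Identify a word $c$ with the family $c_{x,y}=\sum_gc(g,x,y)g$. Then $c\in\C_k$ if and only if $(a_y^{-j}c_{x,y}a_x^i)_{x,y}$ has coefficients in $A_k^i\otimes A_k^j$ for all $i,j\in\{0,1\}$.

Let $\iota$ be the $\F$-linear anti-automorphism of $\F[G]$ with $\iota(g)=g^{-1}$. For $m\in\F[G]$, define
$$c_{x,y}:=\iota(e_y)\,m\,e_x.$$
Then
$$a_y^{-j}c_{x,y}a_x^i=\iota(e_ya_y^j)\,m\,(e_xa_x^i).$$
By Corollary \ref{factor}, this family has coefficients in $A_{15}^i$ when $y$ is fixed, and in $A_{15}^j$ when $x$ is fixed. Hence $c\in\C_k$. Since $c_{x_0,x_0}=m$, the projection is surjective.

Now let $c\in\C_k$ be nonzero at a square $(g,x,y_0)$. The word $c(g,x,\cdot)$ belongs to $A_k^0$, so $c(\cdot,\cdot,y)\neq0$ for at least $3\ell/4$ values of $y$. The conditions at the vertices with $j=0$ show that every word $c(\cdot,\cdot,y)$ lies in $\E_k$. By Proposition \ref{unipar}, the relative weight of $c$ is at least $\frac34\cdot\frac{3}{248q}>\frac1{111q}$.
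\end{proof}

The next proof follows the local correction scheme of \cite{DELLM}. Proposition \ref{expand} takes the place of the spectral hypothesis made there. It is applied through the standard bound for the eigenvalues of a graph with an orientation of small out-degree \cite{Hay}.

\begin{prop}\label{testable}
Let $q\geq2^{20}$ and $15\leq k\leq(q-1)/8$. Then $\C_k$ is $\left(q^4,\frac{1}{500q^3}\right)$-locally testable.
\end{prop}

\begin{proof}
We use the $4\,\#G$ sets of squares at the vertices. Each has $\ell^2\leq q^4$ elements. Let $\mathbf{z}$ be a word, and let $b$ be the number of vertices $w$ with $\mathbf{z}|_w\notin A_k(w)$. It suffices to prove that
\begin{equation}\label{sound}
\frac{b}{4\,\#G}\geq\frac{1}{500q^3}\cdot\frac{\dis(\mathbf{z},\C_k)}{n}.
\end{equation}

Assign to each vertex $w$ an array $M_w\in A_k(w)$: take $M_w=\mathbf{z}|_w$ if this view lies in $A_k(w)$, and $M_w=0$ otherwise. Call an edge \textit{disputed} if the arrays at its two ends differ on the line of squares along that edge. At first there are at most $2\ell b$ disputed edges.

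While it is possible, replace a single array $M_w$ by another element of $A_k(w)$ so as to reduce the number of disputed edges. This process stops after at most $2\ell b$ steps. For the final assignment, let $\varphi(w)$ be the number of disputed edges at $w$, and let $W$ be the set of vertices with $\varphi(w)>0$. Then $\#W\leq4\ell b$.

\medskip
a) Suppose that $W$ is empty. Then the four arrays that contain any given square agree on it, so the arrays are the views of a codeword. This codeword agrees with $\mathbf{z}$ outside the views of at most $b+2\ell b$ vertices. Therefore
$$\frac{\dis(\mathbf{z},\C_k)}{n}\leq\frac{3\ell b\cdot\ell^2}{\ell^2\,\#G}=12\ell\cdot\frac{b}{4\,\#G},$$
and (\ref{sound}) holds.

\medskip
b) Suppose that $\#W\geq\#G/(31q)$. Then $b/(4\,\#G)\geq1/(496q\ell)$, and (\ref{sound}) holds again.

\medskip
c) Suppose finally that $0<\#W<\#G/(31q)$. We show that this is impossible.

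Fix a vertex $w=(h,i,j)$. Let $w_x$ be the other end of its horizontal edge with label $x$, and let $w^y$ be the other end of its vertical edge with label $y$. Define
$$M(x,y):=M_{w^y}(x,y),\qquad M'(x,y):=M_{w_x}(x,y).$$
Then $M(\cdot,y)\in A_k^i$ for all $y$, and $M'(x,\cdot)\in A_k^j$ for all $x$. Let $m$ be the number of points where $M$ and $M'$ differ. Replacing $M_w$ by the array $M''$ of Corollary \ref{agree} would leave at most $32m/\ell$ disputed edges at $w$, and it would not affect any other edge. As the process has stopped, $\varphi(w)\leq32m/\ell$.

If $M(x,y)\neq M'(x,y)$, then the array at the fourth vertex of the corresponding square differs on that square from $M_{w_x}$ or from $M_{w^y}$. So either the vertical edge with label $y$ at $w_x$, or the horizontal edge with label $x$ at $w^y$, is disputed. Consequently
$$\frac{\ell}{32}\,\varphi(w)\leq m\leq\sum_{x\in P}\varphi(w_x)+\sum_{y\in P}\varphi(w^y).$$
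Multiplying by $\varphi(w)$ and summing over $w$, we obtain
\begin{equation}\label{lower}
\frac{\ell}{32}\sum_{w\in W}\varphi(w)^2\leq\sum_{ww'}2\varphi(w)\varphi(w'),
\end{equation}
where the last sum runs over the edges with both ends in $W$.

Next we orient these edges. In each of the four copies of $\Gamma$, Proposition \ref{expand} allows us to delete the vertices of $W$ one at a time, in such a way that each has at most $42q$ edges to the vertices of $W$ not yet deleted. Direct those edges away from it. In total, every vertex then has out-degree at most $84q$ and in-degree at most $2\ell$.

For an edge directed from $w$ to $w'$, use the inequality
$$2\varphi(w)\varphi(w')\leq128\,\varphi(w)^2+\frac{\varphi(w')^2}{128}.$$
It shows that the right-hand side of (\ref{lower}) is at most
$$\left(128\cdot84q+\frac{\ell}{64}\right)\sum_{w\in W}\varphi(w)^2.$$
Since $W$ is not empty, we get $\ell/64\leq10752q$, that is, $q-1\leq688128$. This contradicts $q\geq2^{20}$.
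\end{proof}

We can now state the main result of the paper.

\begin{thm}\label{thmbiv}
Let $t\geq1$, and let $q$ be a prime power with $q\geq2^{20}$ and $q>120t$. There are lengths $n_1\leq n_2\leq\cdots$, tending to infinity and with $n_{s+1}\leq q^4n_s$, and for each $s$ there is a multiplicative chain
$$C_1\subseteq\dots\subseteq C_t\subseteq\F_{q^2}^{\,n_s},$$
such that the following hold for $1\leq j\leq t$.
\begin{enumerate}
\item $C_j$ has rate at least $q^{-4}$.
\item $C_j$ has relative distance at least $1/(111q)$.
\item $C_j$ is $\left(q^4,\frac{1}{500q^3}\right)$-locally testable.
\end{enumerate}
For fixed $q$, the codes and their tests can be constructed deterministically in time polynomial in $n_s$. In particular, for every $t$ and in every characteristic, there is a good locally testable family of multiplicative chains.
\end{thm}

\begin{proof}
Take $C_j=\C_{15j}$ and $n_s=\ell^2\,\#G_s$, and notice that $15t\leq(q-1)/8$. The claims on the lengths follow from Lemma \ref{size}. Items (1) and (2) follow from Proposition \ref{bivpar}, and item (3) is Proposition \ref{testable}.

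The group $G_s$ can be listed by multiplying its generators. Each element is described by $4s\leq8\,\#G_s$ elements of $\F_q$, so this takes polynomial time. The parity checks and the tests are then read from the definition of $\C_k$.
\end{proof}

\begin{remark}
The $\#G$ coordinates in Proposition \ref{bivpar} can carry an arbitrary message. The componentwise product of the encodings in $C_1$ of $j\leq t$ messages is then a word of $C_j$ that carries the componentwise product of the messages. The codes are also locally recoverable: the lines of squares are $(r,\delta)$-recovery sets for $\C_k$, in the sense used in \cite{GHM}, with $(r,\delta)=(2kq+1,\ell-2kq)$.
\end{remark}

\begin{remark}
We have not optimized the constants. The field in Theorem \ref{thmbiv} is independent of the length, but it is large and it grows with $t$. We do not prove the corresponding statement for binary codes, and we make no claim about the length of PCPs.
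\end{remark}

Table \ref{table:par} lists some instances of Theorems \ref{thmuni} and \ref{thmbiv}. In every row the local rate is far below $1/2$, so counting constraints gives no information about the dimension.

\begin{table}[h!]
\centering
\begin{tabular}{l c c c c c}
\hline
Theorem & $q$ & Line length $\ell$ & $\dim A_{15}^i$ & Local rate & Largest $t$\\
\hline
\ref{thmuni} & $2^{8}$ & $65280$ & $7681$ & $<0.12$ & $2$\\
\ref{thmuni} & $2^{10}$ & $1047552$ & $30721$ & $<0.03$ & $8$\\
\ref{thmuni} and \ref{thmbiv} & $2^{20}$ & $2^{40}-2^{20}$ & $31457281$ & $<3\cdot10^{-5}$ & $8738$\\
\hline
\end{tabular}
\caption{Local parameters of some good multiplicative chains over $\F_{q^2}$}
\label{table:par}
\end{table}

\begin{thebibliography}{99}

\bibitem{Adl} V.~E. Adler. Recuttings of polygons. \textit{Funct. Anal. Appl.}, 27, 1993.

\bibitem{BG} E.~Bachmat and E.~Z. Goren. On the non ordinary locus in Hilbert-Blumenthal surfaces. \textit{Math. Ann.}, 313, 1999.

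\bibitem{BCIKS} E.~Ben-Sasson, D.~Carmon, Y.~Ishai, S.~Kopparty, and S.~Saraf. Proximity gaps for Reed-Solomon codes. \textit{J. ACM}, 70, 2023.

\bibitem{BKKMS} E.~Ben-Sasson, Y.~Kaplan, S.~Kopparty, O.~Meir, and H.~Stichtenoth. Constant rate PCPs for Circuit-SAT with sublinear query complexity. \textit{J. ACM}, 63, 2016.

\bibitem{CC} H.~Chen and R.~Cramer. Algebraic geometric secret sharing schemes and secure multi-party computations over small fields. In \textit{Proc. CRYPTO}, 2006.

\bibitem{CHLT} Y.~Chen, M.~M.-Y. Huang, Y.~Liu, and E.-C. Tang. Cubical sheaf complexes with constant expansion with applications to asymptotically good qLTCs. arXiv:2609.28028, 2026.

\bibitem{DELLM} I.~Dinur, S.~Evra, R.~Livne, A.~Lubotzky, and S.~Mozes. Locally testable codes with constant rate, distance, and locality. In \textit{Proc. STOC}, 2022.

\bibitem{DLZ} I.~Dinur, S.~Liu, and R.~Y. Zhang. New codes on high dimensional expanders. arXiv:2308.15563, 2023.

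\bibitem{Dri} V.~G. Drinfeld. Varieties of modules of $F$-sheaves. \textit{Funct. Anal. Appl.}, 21, 1987.

\bibitem{GHM} C.~Galindo, F.~Hernando, and H.~Mart\'in-Cruz. Optimal $(r,\delta)$-LRCs from monomial-Cartesian codes and their subfield-subcodes. arXiv preprint, 2022.

\bibitem{GS} O.~Goldreich and M.~Sudan. Locally testable codes and PCPs of almost-linear length. \textit{J. ACM}, 53, 2006.

\bibitem{Hay} T.~P. Hayes. A simple condition implying rapid mixing of single-site dynamics on spin systems. In \textit{Proc. FOCS}, 2006.

\bibitem{Kee} D.~S. Keeler. Fujita's conjecture and Frobenius amplitude. \textit{Amer. J. Math.}, 130, 2008.

\bibitem{KT} S.~Kopparty and I.~Tamo. Algebraic expander codes. Preprint, 2026.

\bibitem{Lang} S.~Lang. Algebraic groups over finite fields. \textit{Amer. J. Math.}, 78, 1956.

\bibitem{LZ} A.~Leverrier and G.~Z\'emor. Quantum Tanner codes. In \textit{Proc. FOCS}, 2022.

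\bibitem{LMS} H.~H. L\'opez, G.~L. Matthews, and I.~Soprunov. Monomial-Cartesian codes and their duals, with applications to LCD codes, quantum codes, and locally recoverable codes. \textit{Des. Codes Cryptogr.}, 88, 2020.

\bibitem{Meir} O.~Meir. IP = PSPACE using error-correcting codes. \textit{SIAM J. Comput.}, 42, 2013.

\bibitem{PK} P.~Panteleev and G.~Kalachev. Asymptotically good quantum and locally testable classical LDPC codes. In \textit{Proc. STOC}, 2022.

\bibitem{PS} A.~Polishchuk and D.~A. Spielman. Nearly-linear size holographic proofs. In \textit{Proc. STOC}, 1994.

\bibitem{SJ} R.~San-Jos\'e. Asymptotically good binary triorthogonal codes and higher-level transversal gates. arXiv:2609.08203, 2026.

\bibitem{SS} M.~Sipser and D.~A. Spielman. Expander codes. \textit{IEEE Trans. Inform. Theory}, 42, 1996.

\bibitem{Smi} K.~E. Smith. Fujita's freeness conjecture in terms of local cohomology. \textit{J. Algebraic Geom.}, 6, 1997.

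\bibitem{Ste} S.~A. Stepanov. On the number of points of a hyperelliptic curve over a finite prime field. \textit{Izv. Akad. Nauk SSSR Ser. Mat.}, 33, 1969.

\bibitem{SV} Yu.~B. Suris and A.~P. Veselov. Lax matrices for Yang-Baxter maps. \textit{J. Nonlinear Math. Phys.}, 10 (suppl. 2), 2003.

\bibitem{Tan} R.~M. Tanner. A recursive approach to low complexity codes. \textit{IEEE Trans. Inform. Theory}, 27, 1981.

\end{thebibliography}

\end{document}
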